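\documentclass[12pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title[The planar $p$-Calder\'on problem]{Measurable conductivities with superconductive and insulating inclusions in the planar $p$-Calder\'on problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}{\mathrm{d}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
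\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We solve Calder\'on's problem for the equation $\operatorname{div}(\sigma\lvert\nabla u\rvert^{p-2}\nabla u)=0$ in the plane for every exponent $1<p<\infty$, $p\neq2$.
The conductivity is only assumed to be measurable and bounded away from zero and infinity outside Lipschitz inclusions, in which it is zero or infinite.
Measurements on an arbitrarily small boundary arc determine the outermost boundaries of the inclusions, their types, and the conductivity around them.
This is all that boundary measurements can determine.
The proof is a non-linear probe method, in which large solutions make prescribed needles behave as perfect conductors.
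\end{abstract}

\maketitle

\section{Introduction}

This article concerns the recovery of a measurable coefficient~$\sigma$ with values in~$[0,\infty]$ from the boundary behaviour of solutions to
\begin{equation}
\label{eq:pde}
\dive(\sigma\abs{\nabla u}^{p-2}\nabla u)=0
\end{equation}
in a planar domain, where $1<p<\infty$.
The equation expresses conservation of charge in a material where the voltage~$u$ drives the current $-\sigma\abs{\nabla u}^{p-2}\nabla u$.
For $p=2$ the inverse problem is Calder\'on's~\cite{Calderon}, and for other exponents it was posed by Salo and Zhong~\cite{SZ}.

Brander, Ilmavirta and Kar~\cite{BIK} allowed the material to contain insulators and perfect conductors.
They observed that such an inclusion hides whatever it surrounds.
The best conceivable theorem would therefore recover the outermost boundaries of the inclusions, the type of each of them, and the conductivity outside.
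We prove this theorem in the plane for all $p\neq2$, using data on any piece of the boundary and assuming no continuity of the conductivity.
The setting is described in section~\ref{sec:direct-intro}, earlier work in section~\ref{sec:old} and our results in section~\ref{sec:new}.

\subsection{The direct problem}
\label{sec:direct-intro}

Let $\Omega\subset\R^2$ be a bounded, simply connected Lipschitz domain.
We call a measurable function $\sigma\colon\Omega\to[0,\infty]$ \emph{admissible} if
\begin{itemize}
\item $D_0=\sigma^{-1}(0)$ and $D_\infty=\sigma^{-1}(\infty)$ are open sets with Lipschitz boundary, possibly empty,
\item $\bar D_0$, $\bar D_\infty$ and~$\partial\Omega$ are pairwise disjoint, and
\item $\log\sigma$ is bounded in $\Omega\setminus(D_0\cup D_\infty)$.
\end{itemize}
For each $f\in W^{1-1/p,p}(\partial\Omega)$ the energy $\int_\Omega\sigma\abs{\nabla u}^p$, with $0\cdot\infty=0$, has a minimizer among the functions in~$W^{1,p}(\Omega)$ with trace~$f$, and the minimizers are the weak solutions of~\eqref{eq:pde}; see~\cite[Theorem~1.1]{BIK}.
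The Dirichlet-to-Neumann map (DN map)~$\Lambda_\sigma$ sends~$f$ to the resulting boundary current.
We only need the power
\begin{equation}
\ip{\Lambda_\sigma f}{f}=\min\left\{\int_\Omega\sigma\abs{\nabla u}^p;\ u\in W^{1,p}(\Omega),\ u|_{\partial\Omega}=f\right\}.
\end{equation}

The \emph{visible set}~$\Omega_\sigma$ is the component of $\Omega\setminus(\bar D_0\cup\bar D_\infty)$ whose boundary contains~$\partial\Omega$.
The rest of its boundary consists of finitely many Jordan curves.
Such a curve has \emph{insulating type} if it lies in~$\partial D_0$ and \emph{superconductive type} if it lies in~$\partial D_\infty$.

\subsection{Known results}
\label{sec:old}

For $p=2$ and without inclusions, Astala and P\"aiv\"arinta~\cite{AP} proved that~$\Lambda_\sigma$ determines a measurable planar conductivity.
For smooth conductivities an arbitrary boundary arc is enough, by Imanuvilov, Uhlmann and Yamamoto~\cite{IUY}.
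In three dimensions a recent preprint~\cite{OpenAI} gives two measurable conductivities, bounded away from zero and infinity, with the same DN map.

For $p\neq2$ the boundary values of~$\sigma$ and~$\nabla\sigma$ were recovered by Salo and Zhong~\cite{SZ} and by Brander~\cite{Brander}.
The convex hull of an inclusion of finite non-zero conductivity in a constant background was found in~\cite{BKS,BHKS}.
For inclusions of zero or infinite conductivity,~\cite{BIK} gives a superset of the convex hull when the background is constant and only one type is present.
Guo, Kar and Salo~\cite{GKS} proved uniqueness in the plane for ordered pairs of Lipschitz conductivities.

The closest earlier result is that of C\^arstea and Feizmohammadi~\cite{CF}: the full DN map determines a smooth positive conductivity in the plane.
Qiu, Xu, Zhao and Zhou~\cite{QXZZ} have recently proved the same in higher dimensions, and they report an independent proof by Colbrook.
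The proofs in~\cite{CF,QXZZ} linearize the equation at a smooth solution without critical points.
When~$\sigma$ is merely measurable, the weight~$\abs{\nabla u}^{p-2}$ in the linearized equation need not be bounded from above or from below, so the theorem of Astala and P\"aiv\"arinta does not apply to it.

\subsection{New results}
\label{sec:new}

Our main result characterizes the conductivities that give the same measurements.

\begin{theorem}
\label{thm:main}
Let $1<p<\infty$, $p\neq2$.
Let $\Omega\subset\R^2$ be a bounded, simply connected Lipschitz domain and let $\Gamma\subset\partial\Omega$ be non-empty and relatively open.
For admissible conductivities~$\sigma$ and~$\tilde\sigma$ the following are equivalent.
\begin{enumerate}[(i)]
\item $\ip{\Lambda_\sigma f}{f}=\ip{\Lambda_{\tilde\sigma}f}{f}$ for all $f\in W^{1-1/p,p}(\partial\Omega)$ supported in~$\Gamma$.
\item $\Omega_\sigma=\Omega_{\tilde\sigma}$, each component of $\partial\Omega_\sigma\setminus\partial\Omega$ has the same type for both conductivities, and $\sigma=\tilde\sigma$ almost everywhere in~$\Omega_\sigma$.
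\end{enumerate}
\end{theorem}

Together with~\cite{AP}, which covers $p=2$, this gives the Astala--P\"aiv\"arinta theorem for every exponent.

\begin{corollary}
Let $1<p<\infty$ and let~$\Omega$ be as above.
If $\sigma,\tilde\sigma\in L^\infty(\Omega)$ have positive lower bounds and $\Lambda_\sigma=\Lambda_{\tilde\sigma}$, then $\sigma=\tilde\sigma$ almost everywhere.
\end{corollary}

We never linearize the equation.
By duality we may assume $p>2$, and the proof then has two parts.

In section~\ref{sec:growing} we construct solutions~$u_k$ of size roughly~$e^{kh}$, where~$h$ is a harmonic function that depends on the visible set but not on the conductivity in it.
The boundary values of~$u_k$ can be chosen from the data.
We obtain~$h$ by showing that a non-linear logarithm of the solution, defined through the solutions of Wolff~\cite{Wolff}, converges to a holomorphic function.
This is a non-linear counterpart of the subexponential growth estimate in~\cite{AP}.
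Its proof adapts the oscillating test functions of Murat and Tartar~\cite{MT} and Minty's monotonicity argument.

In section~\ref{sec:probe} we add a perturbation of fixed size to~$u_k$.
Since $p>2$, the perturbation sees a perfect conductor where~$\nabla u_k$ is very large and the original material where~$\nabla u_k$ is very small.
In this way the data determine the capacity of any pair of superconductive needles inserted into the body.
If the tips of the needles lie on opposite sides of a point~$z$, at distance~$t$ from it, the capacity is asymptotic to~$c_p\sigma(z)t^{2-p}$ for almost every~$z$.
The use of needles goes back to Ikehata's probe method~\cite{Ikehata}, and the~$u_k$ resemble the localized potentials of~\cite{Gebauer}.
A related effect, in which large data turn a material with a different growth exponent into a perfect conductor or insulator, is studied in~\cite{CFPPT}.

The first part of the proof requires two dimensions and the second requires $p\neq2$.
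We make no claim about measurable conductivities in higher dimensions.

\section{The direct problem}
\label{sec:direct}

We identify~$\R^2$ with~$\CC$, write~$J$ for the counterclockwise rotation by a right angle, and put $q=p/(p-1)$.
The open disc of radius~$r$ about the origin is~$B_r$, and $B=B_1$.

\subsection{Measurements on a circle}

It is convenient to treat the inaccessible boundary as one more inclusion and to measure on an interior circle.

\begin{definition}
A \emph{medium} consists of a bounded Lipschitz domain $X\supset\bar B$, a measurable function $\sigma\colon X\to(0,\infty)$ with $\log\sigma$ bounded and $\sigma=1$ in~$B$, and a type, superconductive or insulating, for each component of~$\partial X$.
\end{definition}

For $0<\eps\leq1$ let $X_\eps=X\setminus\bar B_\eps$, and let~$\W(X_\eps)$ consist of the functions in~$W^{1,p}(X_\eps)$ whose trace is constant on each superconductive component of~$\partial X$.
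A \emph{solution} in~$X_\eps$ is a function $u\in\W(X_\eps)$ such that
\begin{equation}
\label{eq:weak}
\int_{X_\eps}\sigma\abs{\nabla u}^{p-2}\nabla u\cdot\nabla\phi=0
\end{equation}
for all $\phi\in\W(X_\eps)$ vanishing on~$\partial B_\eps$.
For every boundary value on~$\partial B_\eps$ there is exactly one solution, the minimizer of the energy.
By uniform convexity it depends continuously on the boundary value.

We write $Y=X\setminus\bar B$.
If~$u$ is the solution in~$Y$ with boundary value~$f$, and if $w\in\W(Y)$ has boundary value~$g$, we set
\begin{equation}
\E(f)=\int_Y\sigma\abs{\nabla u}^p,
\qquad
\ip{\Lambda f}{g}=\int_Y\sigma\abs{\nabla u}^{p-2}\nabla u\cdot\nabla w.
\end{equation}
The derivative of the convex functional~$\E$ is~$p\Lambda$, so~$\E$ and the DN map~$\Lambda$ determine each other.
Objects belonging to a second medium carry a tilde.
We shall prove the following.

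\begin{theorem}
\label{thm:interior}
Let $1<p<\infty$, $p\neq2$.
If two media have the same DN map, then $X=\tilde X$, the types of the boundary components agree, and $\sigma=\tilde\sigma$ almost everywhere.
\end{theorem}

\begin{proof}[Proof of theorem~\ref{thm:main}, assuming theorem~\ref{thm:interior}]
A function of finite energy in~$\Omega$ is constant on each superconductive curve of~$\partial\Omega_\sigma$.
Conversely, a function in~$W^{1,p}(\Omega_\sigma)$ with this property extends to~$\Omega$ without any increase of energy.
Inside a superconductive curve we extend it by the constant, and inside an insulating curve by a function supported in a collar contained in~$\bar D_0$.
This shows that (ii) implies~(i).

Assume~(i).
Near a point of~$\Gamma$ the boundary is a Lipschitz graph.
Adding a bump to this graph gives a simply connected Lipschitz domain $\Omega'\supset\Omega$ such that $\partial\Omega\setminus\partial\Omega'$ has compact closure in~$\Gamma$ and $\Omega'\setminus\bar\Omega$ contains a closed disc.
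After a translation and a dilation the disc is~$\bar B$.
Let $X=\Omega_\sigma\cup(\Omega'\setminus\Omega)$, extend~$\sigma$ by one, and declare~$\partial\Omega'$ superconductive.
This defines a medium, and~$\tilde\sigma$ defines another.

Let $w\in\W(Y)$ and extend it into the inclusions as above.
Up to an additive constant its trace on~$\partial\Omega$ is supported in~$\Gamma$.
Replace~$w$ in~$\Omega$ by a minimizer for~$\tilde\sigma$ with the same trace.
By~(i) this does not increase the energy, and the result restricts to an element of~$\tilde\W(\tilde Y)$.
Hence $\tilde\E\leq\E$, and equality follows by symmetry.
Theorem~\ref{thm:interior} now gives~(ii).
\end{proof}

\subsection{Conjugate functions}

A Sobolev function with constant trace on some boundary components can be approximated by smooth functions that are constant near those components.
By Stokes' theorem it follows that
\begin{equation}
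\label{eq:wedge}
\int_{X_\eps}\der\phi\wedge\der\psi=0
\end{equation}
if $\phi\in W^{1,p}(X_\eps)$, $\psi\in W^{1,q}(X_\eps)$, and on each component of~$\partial X_\eps$ at least one of the two is constant.

Let~$u$ be a solution in~$X_\eps$.
Testing~\eqref{eq:weak} with functions that are locally constant near~$\partial X$ shows that the net current through each boundary component vanishes.
Thus there is $v\in W^{1,q}(X_\eps)$, unique up to a constant, with
\begin{equation}
\label{eq:system}
\nabla v=\sigma\abs{\nabla u}^{p-2}J\nabla u.
\end{equation}
The test functions in~\eqref{eq:weak} are unrestricted on an insulating component, so~$v$ is constant there.
We call $F=(u,v)$ a \emph{solution pair}.
Its Jacobian is
\begin{equation}
\det DF=\sigma\abs{\nabla u}^p\geq0,
\end{equation}
and $DF=0$ almost everywhere in the set where the Jacobian vanishes.
If~$F$ is a solution pair, so are~$-F$ and~$\delta_sF$, where
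\begin{equation}
\delta_s(u,v)=(e^su,e^{(p-1)s}v),\qquad s\in\R.
\end{equation}

\begin{lemma}
\label{lma:duality}
It is enough to prove theorem~\ref{thm:interior} for $p>2$.
\end{lemma}

\begin{proof}
Define the dual medium by keeping~$X$, replacing~$p$ by~$q$ and~$\sigma$ by~$\sigma^{1-q}$, and interchanging the two types.
Equation~\eqref{eq:system} is equivalent to $\sigma^{1-q}\abs{\nabla v}^{q-2}\nabla v=J\nabla u$.
By~\eqref{eq:wedge}, $(u,v)$ is a solution pair if and only if~$(v,-u)$ is a solution pair of the dual medium.
Up to a sign, $\Lambda(u|_{\partial B})$ is the tangential derivative of~$v$ on~$\partial B$.
Knowing~$\Lambda$ is therefore the same as knowing the traces on~$\partial B$ of all solution pairs in~$Y$.
Consequently two media have the same DN map if and only if their duals do.
\end{proof}

From now on $p>2$, so $1<q<2$.
We use two classical regularity properties of a solution pair in~$X_\eps$, $\eps<1$, for which~$u$ is smooth on~$\partial B_\eps$.
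\begin{enumerate}[(R1)]
\item
The map~$F$ is continuous on~$\bar X_\eps$ and of class~$C^1$ on $B\setminus B_\eps$.
Indeed, solutions of equations of $p$-Laplace type with measurable coefficients are H\"older continuous~\cite[Theorem~6.6]{HKM}.
This applies to~$u$ and~$v$, and it applies at~$\partial X$ after a bi-Lipschitz flattening and an odd or even reflection.
The~$C^1$ regularity up to~$\partial B_\eps$ is proved in~\cite{Lieberman}.
\item
If~$u$ is not constant on~$\partial B_\eps$, its critical points in $B\setminus\bar B_\eps$ are isolated.
This holds for any non-constant $p$-harmonic function in a planar domain~\cite{Manfredi}.
\end{enumerate}

\subsection{Integrals of the Jacobian}

For a locally bounded map $\Psi\in W^{1,1}_{\mathrm{loc}}$ the distributional Jacobian is defined by
\begin{equation}
\ip{\Det D\Psi}{\eta}=-\int\Psi^1\,\der\eta\wedge\der\Psi^2,\qquad\eta\in C_0^\infty.
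\end{equation}
If~$\Psi$ is locally a smooth function of a solution pair, then
\begin{equation}
\label{eq:Det}
\Det D\Psi=\det D\Psi.
\end{equation}
To see this, mollify~$u$ and~$v$.
The mollifications converge locally uniformly and their gradients converge in the dual spaces~$L^p$ and~$L^q$, so both sides pass to the limit.

The next lemma says that the inclusions do not contribute to the argument principle.

\begin{lemma}
\label{lma:degree}
Let~$F$ be a solution pair as in~\textup{(R1)}.
Let~$U$ be a disc with closure in $B\setminus\bar B_\eps$, or let $U=X_\rho$ with $\eps\leq\rho<1$.
Orient the circle $\partial U\setminus\partial X$ as a part of~$\partial U$, and let~$d_U(w)$ be the winding number of its image under~$F$ about~$w$.
Then
\begin{equation}
\int_U\psi(F)\det DF=\int_{\R^2}\psi(w)d_U(w)\,\der w
\end{equation}
for all Borel functions $\psi\geq0$.
\end{lemma}

\begin{proof}
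It suffices to take $\psi\in C_0^\infty(\R^2)$.
Write $\psi\,\der w_1\wedge\der w_2=\der\omega$.
Approximate~$F$ in $W^{1,p}\times W^{1,q}$, and in~$C^1$ near the circle, by smooth maps~$F_j$ that have one constant component near each component of~$\partial X$.
Each curve of~$\partial X$ is then mapped into a line, so the integral of~$F_j^*\omega$ over it is zero.
Stokes' theorem and a passage to the limit show that the left-hand side is the integral of~$F^*\omega$ over the circle.
This equals the right-hand side.
\end{proof}

\section{Exponentially growing solutions}
\label{sec:growing}

\subsection{Wolff solutions and a non-linear logarithm}

By~\cite{Wolff} and \cite[Lemma~3.1]{SZ} there is a smooth periodic function~$a$ with $a^2+(a')^2>0$ and
\begin{equation}
\label{eq:ode}
a''+\frac{(2p-3)(a')^2+(p-1)a^2}{(p-1)(a')^2+a^2}\,a=0,
\end{equation}
for which~$e^xa(y)$ is $p$-harmonic.
Together with its conjugate it gives the map
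\begin{equation}
W(x+iy)=\bigl(e^xa(y),e^{(p-1)x}b(y)\bigr),
\qquad
b=-\frac{(a^2+(a')^2)^{(p-2)/2}a'}{p-1}.
\end{equation}
This map solves~\eqref{eq:system} with $\sigma=1$, and $\det DW>0$.

By~\eqref{eq:ode} the vector~$(a,-a')$ turns counterclockwise.
Let~$P$ be the time it takes to complete its first full turn.
The turn multiplies the vector by a positive number, which is one because the equation is homogeneous and~$a$ is periodic.
Thus the curve $y\mapsto W(iy)$ has period~$P$ and winds once around the origin.
It is transversal to the orbits of~$\delta_s$, since $W(z+s)=\delta_sW(z)$ and $\det DW>0$.
It follows that~$W$ induces a diffeomorphism $\CC/iP\Z\to\R^2\setminus\{0\}$.

For a positive integer~$k$ the map
\begin{equation}
W_k(z)=\bigl(W^1(kz),k^{p-2}W^2(kz)\bigr)
\end{equation}
also solves~\eqref{eq:system} with $\sigma=1$.

\begin{definition}
The \emph{$k$-logarithm} of a solution pair~$F$ is the map $\Phi=h+i\theta$ defined away from the zeros of~$F$ by $F=W_k\circ\Phi$.
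\end{definition}

The real part~$h$ is single-valued and satisfies $\abs{u}\leq Ce^{kh}$.
Replacing~$F$ by~$\delta_sF$ adds~$s/k$ to it.
Along a closed curve a continuous branch of~$\theta$ increases by~$P/k$ times the winding number of~$F$ about the origin.

A continuous function is called \emph{monotone} if its maximum and minimum over each closed disc in its domain are attained on the boundary of the disc.
Integration over concentric circles shows that a monotone Sobolev function satisfies
\begin{equation}
\label{eq:osc}
\osc_{B(z,r)}g\leq\frac1r\int_{B(z,2r)}\abs{\nabla g}.
\end{equation}

\begin{lemma}
\label{lma:log}
Let $\Phi=h+i\theta$ be a branch of the $k$-logarithm of a solution pair.
Then~$h$ and~$\theta$ are monotone, $\det D\Phi\geq0$, and
\begin{equation}
\label{eq:distortion}
\abs{D\Phi}^q\leq C(1+\det D\Phi),
\end{equation}
where~$C$ is independent of~$k$ and of the solution pair.
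\end{lemma}

\begin{proof}
We have $DW_k(x+iy)=\diag(ke^{kx},(ke^{kx})^{p-1})A(ky)$, where~$A$ is a smooth periodic matrix with positive determinant.
Put
\begin{equation}
\label{eq:xi}
\xi=\frac{\nabla u}{ke^{kh}}.
\end{equation}
By the chain rule the rows of~$A(k\theta)D\Phi$ are~$\xi$ and $\sigma\abs{\xi}^{p-2}J\xi$.
Hence~$\det D\Phi$ is comparable to~$\abs{\xi}^p$ and $\abs{D\Phi}\leq C(\abs{\xi}+\abs{\xi}^{p-1})$.
This gives~\eqref{eq:distortion}.

Suppose that $\max_{\partial D}h<M<\max_{\bar D}h$ for a disc~$D$.
Choose a smooth~$\chi$ with $\chi=0$ on $(-\infty,M]$ and $\chi'>0$ on~$(M,\infty)$.
Then~$\chi(h)$ has compact support in~$D$, and~\eqref{eq:Det} applied to~$(\chi(h),\theta)$ gives $\int_D\chi'(h)\det D\Phi=0$.
So $\xi=0$ and $D\Phi=0$ almost everywhere in $D\cap\{h>M\}$.
Thus~$(h-M)_+$ is constant in~$D$, a contradiction.
The same argument applies to~$-h$ and to~$\pm\theta$.
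\end{proof}

The next proposition is the main analytic step.
It shows that the conductivity disappears from the logarithm as $k\to\infty$.

\begin{proposition}
\label{prop:holomorphic}
Let $F_k=(u_k,v_k)$ be solution pairs that are defined and have no zeros in a disc~$D$.
Let $\Phi_k=h_k+i\theta_k$ be a branch of the $k$-logarithm of~$F_k$ in~$D$.
Suppose that $\int_D\det D\Phi_k$ is bounded and that~$\Phi_k$ is bounded at one point.
Then the following hold along a subsequence.
\begin{enumerate}[(i)]
\item $\Phi_k$ converges locally uniformly to a holomorphic function~$\Phi$.
\item $\det D\Phi_k\to\abs{\Phi'}^2$ in the sense of distributions.
\item If~$\Phi$ is not constant, the measure of $S_k=\{z\in D;\abs{\nabla u_k}<e^{kh_k}\}$ tends to zero.
\end{enumerate}
\end{proposition}

\begin{proof}
By lemma~\ref{lma:log} and~\eqref{eq:osc} the sequence is locally bounded in~$W^{1,q}$ and in~$L^\infty$.
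Pass to a subsequence such that $\Phi_k\to\Phi$ weakly in~$W^{1,q}_{\mathrm{loc}}$ and strongly in~$L^p_{\mathrm{loc}}$.
We may also assume that $\abs{D\Phi_k}\to G$ weakly in~$L^q$ and that the indicator functions of~$S_k$ converge weakly in~$L^2$ to a function $\chi\geq0$.
The exponents~$p$ and~$q$ are dual, so~\eqref{eq:Det} gives $\det D\Phi_k\to\Det D\Phi$.

\textbf{Step 1: comparison with a Wolff solution.}
Fix $\kappa>0$ and $\zeta\in\CC\setminus\{0\}$; the constants in this step may depend on them.
Let $L=\diag(1,\kappa\abs{\zeta}^{p-2})$.
Then $V_k(z)=LW_k(\zeta z)$ solves~\eqref{eq:system} with the constant conductivity~$\kappa$.

The map~$L^{-1}$ preserves orientation and commutes with~$\delta_s$.
It therefore lifts to a diffeomorphism~$T$ of~$\CC$ with $W\circ T=L^{-1}W$, and~$T$ commutes with real translations and with the translation by~$iP$.
In particular $T-\mathrm{id}$ and~$DT$ are bounded.
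The maps
\begin{equation}
\Psi_k=\frac{T(k\Phi_k)}{k\zeta}
\end{equation}
satisfy $F_k=V_k\circ\Psi_k$, $\abs{\zeta\Psi_k-\Phi_k}\leq C/k$ and $\abs{D\Psi_k}\leq C\abs{D\Phi_k}$.
Hence they converge to~$\Phi/\zeta$ weakly in~$W^{1,q}_{\mathrm{loc}}$ and strongly in~$L^p_{\mathrm{loc}}$.
Since $\det(D\Psi_k-I)=\det D\Psi_k-\dive\Psi_k+1$, we obtain from~\eqref{eq:Det} that
\begin{equation}
\label{eq:det-limit}
\det(D\Psi_k-I)\to\Det D(\Phi/\zeta-\mathrm{id})
\end{equation}
in the sense of distributions.

Let~$\xi_k$ be as in~\eqref{eq:xi} and put $\xi_k'=(\nabla V_k^1)(\Psi_k)/(ke^{kh_k})$.
As $T-\mathrm{id}$ is bounded, we have $C^{-1}\leq\abs{\xi_k'}\leq C$.
The chain rule gives
\begin{equation}
\begin{split}
\det(D\Psi_k-I)
&=\frac{\det\bigl(DF_k-(DV_k)(\Psi_k)\bigr)}{\det (DV_k)(\Psi_k)}\\
&=\frac{\bigl(\sigma\abs{\xi_k}^{p-2}\xi_k-\kappa\abs{\xi_k'}^{p-2}\xi_k'\bigr)\cdot(\xi_k-\xi_k')}{\kappa\abs{\xi_k'}^p}.
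\end{split}
\end{equation}
The inequality $(\abs{\xi}^{p-2}\xi-\abs{\xi'}^{p-2}\xi')\cdot(\xi-\xi')\geq c\abs{\xi-\xi'}^p$, Young's inequality and the boundedness of~$\sigma$ yield
\begin{equation}
\det(D\Psi_k-I)\geq c\abs{\xi_k-\xi_k'}^p-C\abs{\sigma-\kappa}.
\end{equation}
On~$S_k$ we have $\abs{\xi_k}<1/k$, so there $\abs{\xi_k-\xi_k'}$ is bounded from below for large~$k$.
By~\eqref{eq:det-limit}, every non-negative $\eta\in C_0^\infty(D)$ satisfies
\begin{equation}
\label{eq:minty}
c\int\chi\eta\leq\ip{\Det D(\Phi/\zeta-\mathrm{id})}{\eta}+C\int\abs{\sigma-\kappa}\eta.
\end{equation}
The subsequence does not depend on~$\kappa$ or~$\zeta$.

\textbf{Step 2: localization.}
Let~$z_0$ be a Lebesgue point of~$\sigma$, $\chi$, $G$ and~$D\Phi$.
Passing to the limit in~\eqref{eq:osc} shows that the essential oscillation of~$\Phi$ on~$B(z_0,r)$ is~$O(r)$.
After subtraction of their mean values, the maps $r^{-1}\Phi(z_0+r\,\cdot\,)$ are thus uniformly bounded on~$B$, and they converge in~$W^{1,1}(B)$ to the linear map~$D\Phi(z_0)$.
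Their distributional Jacobians converge as well.

In~\eqref{eq:minty} take $\kappa=\sigma(z_0)$ and $\eta(z)=r^{-2}\eta_0((z-z_0)/r)$, where $\eta_0\in C_0^\infty(B)$ is non-negative with integral one.
Letting $r\to0$ gives
\begin{equation}
\label{eq:pointwise}
0\leq c\chi(z_0)\leq\frac{\abs{\partial\Phi(z_0)-\zeta}^2-\abs{\bar\partial\Phi(z_0)}^2}{\abs{\zeta}^2}
\end{equation}
for all $\zeta\neq0$.
Letting $\zeta\to\partial\Phi(z_0)$ in the numerator shows that $\bar\partial\Phi(z_0)=0$.
By Weyl's lemma~$\Phi$ is holomorphic, and~(ii) follows.
If~$\Phi$ is not constant, we may take $\zeta=\Phi'(z_0)$ in~\eqref{eq:pointwise} for almost every~$z_0$.
Then $\chi=0$, which is~(iii).

\textbf{Step 3: uniform convergence.}
Let $\bar B(z,2r)\subset D$.
By Fubini's theorem there are circles about~$z$ with radii $r_k\in(r,2r)$ on which $\Phi_k-\Phi$ is bounded in~$W^{1,q}$ and tends to zero in~$L^1$.
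Since $q>1$, it tends to zero uniformly on these circles.
Monotonicity gives
\begin{equation}
\limsup_{k\to\infty}\sup_{B(z,r)}\abs{\Phi_k-\Phi}\leq2\osc_{B(z,2r)}\Phi.
\end{equation}
Covering a compact set by small discs proves~(i).
\end{proof}

\subsection{Solutions with prescribed zeros}

To use the logarithm we need solution pairs that do not vanish in the unknown part of the medium.
We obtain them by placing all their zeros in~$B$.

\begin{definition}
A solution pair~$(u,v)$ in~$X_\eps$, $\eps<1$, has \emph{order~$k$} if~$u|_{\partial B_\eps}$ is a non-constant trigonometric polynomial of degree at most~$k$.
\end{definition}

\begin{lemma}
\label{lma:zeros}
Let $Z\subset B\setminus\bar B_\eps$ be a set of~$k$ points.
\begin{enumerate}[(i)]
\item There is a solution pair of order~$k$ that vanishes on~$Z$.
For two media with the same DN map, such pairs can be chosen to agree in $B\setminus B_\eps$.
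\item A solution pair~$F$ of order~$k$ that vanishes on~$Z$ has no other zeros in~$\bar X_\eps$.
It winds once about the origin along a small circle about any point of~$Z$.
Moreover, $d_{X_\eps}\leq k$ and $d_{X_\eps}(0)=k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i)
To a real trigonometric polynomial~$f$ of degree at most~$k$ and a number~$c$ associate the solution pair~$F$ for which $u|_{\partial B_\eps}=f$ and~$v$ has mean value~$c$.
The map $(f,c)\mapsto F|_Z$ from~$\R^{2k+2}$ to~$\R^{2k}$ is odd.
It is continuous by continuous dependence in $W^{1,p}\times W^{1,q}$ and the interior H\"older estimates.
By the Borsuk--Ulam theorem it vanishes at some $(f,c)\neq0$.
If~$f$ were constant, then~$F$ would be constant and hence zero, which would force $(f,c)=0$.

The restriction of~$u$ to the annulus $B\setminus\bar B_\eps$ is the unique minimizer of
\begin{equation}
w\mapsto\int_{B\setminus\bar B_\eps}\abs{\nabla w}^p+\E(w|_{\partial B})
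\end{equation}
subject to $w|_{\partial B_\eps}=f$.
If $\E=\tilde\E$, the solution for the second medium with the same~$f$ therefore agrees with~$u$ in the annulus.
Its conjugate can be chosen to agree with~$v$ there.

(ii)
A non-constant trigonometric polynomial of degree at most~$k$ takes each value at most~$2k$ times.
So the curve~$F|_{\partial B_\eps}$ meets each vertical line at most~$2k$ times, and $d_{X_\eps}\leq k$.

By~(R2), $F$ is a local diffeomorphism in the annulus outside a discrete set, so it has at most countably many zeros there.
Choose small discs $D_1,\dots,D_k$ about the points of~$Z$, with disjoint closures in the annulus, and $\delta>0$ such that $\abs{F}>\delta$ on every~$\partial D_j$.
On~$B_\delta$ the function~$d_{D_j}$ equals an integer~$d_j$.
As $\det DF>0$ almost everywhere near the centre of~$D_j$, lemma~\ref{lma:degree} gives $d_j\geq1$.

Let $X'=X_\eps\setminus\bigcup_j\bar D_j$.
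By lemma~\ref{lma:degree} again,
\begin{equation}
0\leq\int_{X'\cap\{\abs{F}<\delta\}}\det DF=\int_{B_\delta}\Bigl(d_{X_\eps}-\sum_{j=1}^kd_j\Bigr)\leq0.
\end{equation}
Hence all~$d_j$ equal one, $d_{X_\eps}=k$ almost everywhere in~$B_\delta$, and $(\delta-\abs{F})_+$ has zero gradient in~$X'$.
This function vanishes on~$\partial D_j$ and~$X'$ is connected, so $\abs{F}\geq\delta$ on the closure of~$X'$.
In particular~$d_{X_\eps}(0)$ is defined and equals~$k$.
The discs can be taken arbitrarily small, so there are no zeros outside~$Z$.
\end{proof}

\subsection{The limiting exponent}

For $a\in X$ let
\begin{equation}
N(z,a)=\log\abs{z-a}-\log\abs{z}+H(z,a),
\end{equation}
where $H(\cdot,a)\in W^{1,2}(X)$ is the harmonic function with mean zero for which $\partial_\nu N(\cdot,a)=0$ on all of~$\partial X$.
This Neumann function depends only on the domain~$X$.
The solution operator of the Neumann problem is bounded from the functions in~$L^\infty(\partial X)$ with mean zero to $W^{1,2}(X)\cap C(\bar X)$.
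Hence $a\mapsto H(\cdot,a)$ is a harmonic function on~$X$ with values in that space.

Fix distinct points $a_1,\dots,a_m\in B\setminus\{0\}$ and weights $\mu_j>0$ with sum one.
Let $X^*=X\setminus\{0,a_1,\dots,a_m\}$, and fix $z_0\in B\cap X^*$ and $t\in\R$.
For each large~$k$ choose integers~$k_j$ with sum~$k$ so that $k_j/k\to\mu_j$.
Let~$Z_k$ consist of~$k_j$ distinct points of~$B(a_j,1/k)$ for each~$j$.

\begin{proposition}
\label{prop:exponent}
Let $F_k=(u_k,v_k)$ be a solution pair of order~$k$ in~$X_{1/k}$ that vanishes on~$Z_k$, and let $\Phi_k=h_k+i\theta_k$ be its $k$-logarithm.
Normalize~$F_k$ by a dilation~$\delta_s$ so that $h_k(z_0)=t$.
Then~$h_k$ converges locally uniformly in~$X^*$ to
\begin{equation}
\label{eq:h}
h=t+\frac{P}{2\pi}\sum_{j=1}^m\mu_j\bigl(N(\cdot,a_j)-N(z_0,a_j)\bigr).
\end{equation}
On each compact subset of~$X^*$ the inequality $\abs{\nabla u_k}\geq e^{kh_k}$ holds outside a set whose measure tends to zero.
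\end{proposition}

\begin{proof}
\textbf{Step 1: compactness.}
The map~$W_k$ takes $\R\times[0,P/k)$ bijectively onto $\R^2\setminus\{0\}$, and $d_{X_{1/k}}\leq k$.
Lemma~\ref{lma:degree} therefore gives
\begin{equation}
\label{eq:area}
\int_{X_{1/k}}\psi(h_k)\det D\Phi_k\leq P\int_\R\psi
\end{equation}
for all Borel functions $\psi\geq0$.
Take $\psi(s)=(1+s^2)^{-q/2}$, which is integrable.
By~\eqref{eq:distortion} the gradients of~$\arsinh h_k$ are bounded in~$L^q$.
These functions are monotone away from~$Z_k$ and bounded at~$z_0$, and~$X^*$ is connected.
By~\eqref{eq:osc} the functions~$h_k$ are locally bounded in~$X^*$.
Then~\eqref{eq:area} shows that~$\det D\Phi_k$ is locally bounded in~$L^1$.

Apply proposition~\ref{prop:holomorphic} on a countable cover of~$X^*$ by discs, choosing branches of~$\theta_k$ that are bounded at the centres.
Along a subsequence~$h_k$ converges locally uniformly to a harmonic function~$h$, and the branches of~$\theta_k$ converge to harmonic conjugates of~$h$.
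By part~(ii) of that proposition and~\eqref{eq:area},
\begin{equation}
\label{eq:area-limit}
\int_{X^*}\frac{\abs{\nabla h}^2}{1+h^2}\leq\pi P.
\end{equation}

\textbf{Step 2: the singularities.}
By~\eqref{eq:area-limit} we have $\arsinh h\in W^{1,2}(B)$.
Trudinger's inequality shows that $\exp(2\abs{\arsinh h})$ is integrable, so $h\in L^2(B)$.
A square integrable harmonic function in a punctured disc has at most a logarithmic singularity.
Its coefficient is the period of the conjugate divided by~$2\pi$.

By lemma~\ref{lma:zeros}, the winding number of~$F_k$ along a fixed small counterclockwise circle is~$k_j$ if the centre is~$a_j$ and~$-k$ if the centre is the origin.
The periods of the conjugate of~$h$ are thus~$P\mu_j$ and~$-P$.
So~$h$ has the same singularities as the right-hand side of~\eqref{eq:h}.

\textbf{Step 3: the boundary condition.}
Choose $\rho<1$ with all $a_j\in B_\rho$.
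The winding number of~$F_k$ along~$\partial B_\rho$ is zero.
Let~$I_k$ be the interval~$h_k(\partial B_\rho)$; these intervals are uniformly bounded.
A point $w=W_k(x+iy)$ with $x\notin I_k$ can be joined to the origin or to infinity without meeting~$F_k(\partial B_\rho)$, so $d_{X_\rho}(w)=0$.
By lemma~\ref{lma:degree} we have $DF_k=0$ almost everywhere in $X_\rho\cap\{h_k\notin I_k\}$.
Since~$X_\rho$ is connected, this set is empty.
Thus~$h_k$ is uniformly bounded in~$X_\rho$, and~$D\Phi_k$ is bounded in~$L^q(X_\rho)$ by~\eqref{eq:area} and~\eqref{eq:distortion}.

The map~$F_k$ takes each component of~$\partial X$ into a horizontal or vertical segment that does not contain the origin.
Such a segment avoids one of the coordinate half-axes.
The preimage of a half-axis under~$W_k$ is a family of horizontal lines with spacing~$P/k$.
It follows that~$\theta_k$ has a continuous single-valued branch on~$\bar X_\rho$, whose oscillation on each component of~$\partial X$ is at most~$P/k$.

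After subtracting constants and passing to a subsequence,~$\theta_k$ converges weakly in~$W^{1,q}(X_\rho)$ to a conjugate~$\theta$ of~$h$.
The trace of~$\theta$ is constant on each component of~$\partial X$.
Since~$h$ is bounded in~$X_\rho$, estimate~\eqref{eq:area-limit} gives $h,\theta\in W^{1,2}(X_\rho)$.
By the Cauchy--Riemann equations and~\eqref{eq:wedge} we have $\int\nabla h\cdot\nabla\phi=0$ for all smooth~$\phi$ vanishing near~$\bar B_\rho$.
That is, $\partial_\nu h=0$ on~$\partial X$.

Uniqueness for the Neumann problem and $h(z_0)=t$ now give~\eqref{eq:h}.
This function is not constant on any disc, so the last claim holds along the subsequence by proposition~\ref{prop:holomorphic}(iii).
The argument can be started from any subsequence, so both claims hold for the whole sequence.
\end{proof}

\section{The probe method for the $p$-Calder\'on problem}
\label{sec:probe}

Throughout this section we consider two media with the same DN map.

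\subsection{Detecting the inclusions}

Proposition~\ref{prop:exponent} turns the search for the inclusions into a problem for the Laplace equation.
There the classical argument with singular solutions applies, as in~\cite{Ikehata}.

\begin{proposition}
\label{prop:domain}
We have $X=\tilde X$.
\end{proposition}

\begin{proof}
Apply proposition~\ref{prop:exponent} with $m=1$ to both media.
By lemma~\ref{lma:zeros}(i) we can arrange that $h_k=\tilde h_k$ in $B\setminus B_{1/k}$.
Hence $\nabla_zH(z,a)=\nabla_z\tilde H(z,a)$ for $z,a\in B$.
Both sides are harmonic in each variable.
So the equality holds for all~$z$ and~$a$ in the component~$G$ of $X\cap\tilde X$ that contains~$B$.
In particular the indicator function
\begin{equation}
I(a)=-2\pi\,\partial_{z_1}\partial_{a_1}H(z,a)\big|_{z=a},
\end{equation}
where the subscript refers to the first coordinate, is continuous in~$X$ and agrees with~$\tilde I$ in~$G$.

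Let $g=\partial_{a_1}H(\cdot,a)$ and $\phi=\partial_{a_1}\log\abs{\,\cdot-a}$, so that $\partial_\nu g=-\partial_\nu\phi$ on~$\partial X$.
Differentiating Green's representation formula for~$g$ at~$a$ gives
\begin{equation}
\begin{split}
I(a)&=\int_{\partial X}(\phi\,\partial_\nu g-g\,\partial_\nu\phi)
=\int_X\abs{\nabla g}^2+\int_{\R^2\setminus X}\abs{\nabla\phi}^2\\
&\geq\int_{\R^2\setminus X}\frac{\der z}{\abs{z-a}^4}.
\end{split}
\end{equation}
As~$X$ is Lipschitz, $I(a)\to\infty$ when $a\to\partial X$.

If $G\neq\tilde X$, there is a point of~$\partial G$ in~$\tilde X$, and it must lie on~$\partial X$.
When~$a$ tends to this point within~$G$, the function~$I$ blows up while~$\tilde I$ stays bounded.
Thus $G=\tilde X$, and by symmetry $G=X$.
\end{proof}

The two media now have the same set~$Y$ and the same function~$N$.
We do not yet know that the types agree, so the spaces~$\W(Y)$ and~$\tilde\W(Y)$ might differ.

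\subsection{Solutions concentrated on needles}

A \emph{needle} is a simple polygonal arc in $X\setminus B$ that meets~$\partial B$ exactly at its initial point.
Fix two disjoint needles~$\gamma_0$ and~$\gamma_1$.
Let~$U_\delta$ be the open $\delta$-neighbourhood of $\gamma=\gamma_0\cup\gamma_1$, with~$\delta$ so small that $\bar U_\delta\subset X$.

\begin{lemma}
\label{lma:runge}
There is a function~$h$ of the form~\eqref{eq:h} that is positive on~$\gamma$ and negative on $\bar Y\setminus U_\delta$.
\end{lemma}

\begin{proof}
Let $K=\gamma\cup(\bar Y\setminus U_\delta)$, and let $g\in C(K)$ equal~$1$ on~$\gamma$ and~$-1$ elsewhere.
We first show that~$g$ belongs to the closed linear span of the constants and the functions~$N(\cdot,a)$, $a\in B$.

Let~$\mu$ be a signed measure on~$K$ that annihilates all these functions.
The function $a\mapsto\int N(z,a)\,\der\mu(z)$ is harmonic in $X\setminus K=(B\cup U_\delta)\setminus\gamma$ and vanishes in~$B$.
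This open set is connected, so the function vanishes in all of it.
Its flux through a Jordan curve that closely surrounds~$\gamma_j$ is~$2\pi\mu(\gamma_j)$.
Thus $\mu(\gamma)=0$.
Since also $\mu(K)=0$, we get $\int g\,\der\mu=0$, and the Hahn--Banach theorem proves the assertion.

It remains to make the coefficients positive.
For $z\in K$ the function~$N(z,\cdot)$ is harmonic in~$B$ and vanishes at the origin.
Let $\abs{a}<\rho<1$, let~$\Pi_a$ be the Poisson kernel of~$B_\rho$ at~$a$, and let $C>\max\Pi_a$.
Then
\begin{equation}
-N(z,a)=\int_{\partial B_\rho}N(z,a')\bigl(C-\Pi_a(a')\bigr)\,\der s(a').
\end{equation}
The Riemann sums of this integral converge uniformly on~$K$ and have positive coefficients.
So there is a finite sum $c_0+\sum_{j\geq1}c_jN(\cdot,a_j)$, with $c_j>0$ and $a_j\in B\setminus\{0\}$ for $j\geq1$, whose distance to~$g$ is less than one.
A positive multiple of it has the form~\eqref{eq:h}.
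\end{proof}

\begin{lemma}
\label{lma:localized}
There are boundary values~$f_k$ on~$\partial B$ and an open set $O\supset\gamma$ such that the corresponding solutions~$u_k$ in~$Y$ satisfy
\begin{equation}
\label{eq:localized}
\begin{aligned}
&\nabla u_k\to0&&\text{in }L^p(Y\setminus U_\delta),\\
&\abs{\nabla u_k}\to\infty&&\text{in measure on }O\cap Y.
\end{aligned}
\end{equation}
The same holds for the solutions~$\tilde u_k$ of the second medium with the same boundary values.
\end{lemma}

\begin{proof}
Take~$h$ from lemma~\ref{lma:runge} and the corresponding solutions from proposition~\ref{prop:exponent}.
By lemma~\ref{lma:zeros}(i) we may assume that $u_k=\tilde u_k$ on~$\partial B$, and we call this trace~$f_k$.
What follows applies to both media.

Let~$O$ be a neighbourhood of~$\gamma$ with compact closure in $X^*\cap\{h>0\}$.
The second statement in~\eqref{eq:localized} is immediate from proposition~\ref{prop:exponent}.

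Choose a smooth $\eta\geq0$ on~$\bar X$ that equals one near $\bar Y\setminus U_\delta$ and whose support avoids the singularities of~$h$ and lies in~$\{h<0\}$.
Since $\abs{u_k}\leq Ce^{kh_k}$, we have $u_k\to0$ uniformly on compact subsets of $X\cap\operatorname{supp}\eta$.
This extends up to~$\partial X$.
Indeed, let~$M_k$ be the maximum of~$\abs{u_k}$ on the inner boundary of a fixed thin collar of~$\partial X$.
The functions $(\pm u_k-M_k)_+$ in the collar, extended by zero, are test functions in~\eqref{eq:weak}, so they vanish.

Finally, testing~\eqref{eq:weak} with~$\eta^pu_k$ gives the Caccioppoli inequality
\begin{equation}
\int\eta^p\abs{\nabla u_k}^p\leq C\int\abs{u_k}^p\abs{\nabla\eta}^p,
\end{equation}
and the right-hand side tends to zero.
\end{proof}

\subsection{Superconductive needles}

As $p>2$, functions in~$W^{1,p}(Y)$ are H\"older continuous on~$\bar Y$.
The capacity of the pair of needles is
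\begin{equation}
\capa(\gamma_0,\gamma_1)=\inf\left\{\int_Y\sigma\abs{\nabla w}^p;\ w\in\W(Y),\ w|_{\gamma_0}=0,\ w|_{\gamma_1}=1\right\}.
\end{equation}
It is the power that the medium would consume if the needles were perfect conductors held at potentials zero and one.

\begin{proposition}
\label{prop:capacity}
We have $\capa(\gamma_0,\gamma_1)=\widetilde{\capa}(\gamma_0,\gamma_1)$ for any two disjoint needles.
\end{proposition}

\begin{proof}
For $\xi,\omega\in\R^2$ let
\begin{equation}
R(\xi,\omega)=\abs{\xi+\omega}^p-\abs{\xi}^p-p\abs{\xi}^{p-2}\xi\cdot\omega.
\end{equation}
Taylor's formula gives the standard inequalities
\begin{align}
R(\xi,\omega)&\geq c\bigl(\abs{\omega}^p+\abs{\xi}^{p-2}\abs{\omega}^2\bigr),\label{eq:R-lower}\\
\bigl\lvert R(\xi,\omega)-\abs{\omega}^p\bigr\rvert&\leq C\abs{\xi}\bigl(\abs{\xi}+\abs{\omega}\bigr)^{p-1}.\label{eq:R-small}
\end{align}

Let~$\tilde w$ be a competitor for~$\widetilde{\capa}(\gamma_0,\gamma_1)$ that is constant near each needle.
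Such competitors give the same infimum.
Indeed, any competitor can be composed with $s\mapsto\min\{(s-\tau)_+/(1-2\tau),1\}$, and this multiplies its energy by at most~$(1-2\tau)^{-p}$.
Put $E=\int_Y\tilde\sigma\abs{\nabla\tilde w}^p$ and $f=\tilde w|_{\partial B}$.
By symmetry it suffices to prove that $\capa(\gamma_0,\gamma_1)\leq E$.

Let~$\delta$ be so small that $\nabla\tilde w=0$ in $U_\delta\cap Y$, and take~$f_k$, $u_k$ and~$\tilde u_k$ from lemma~\ref{lma:localized}.
The number
\begin{equation}
b_k=\E(f_k+f)-\E(f_k)-p\ip{\Lambda f_k}{f}
\end{equation}
is the same for both media.
By the definitions of~$\E$ and~$\Lambda$,
\begin{equation}
\label{eq:bk}
b_k=\min\left\{\int_Y\sigma R(\nabla u_k,\nabla w);\ w\in\W(Y),\ w|_{\partial B}=f\right\},
\end{equation}
and the analogous formula holds for the second medium.
In that formula we insert~$\tilde w$.
The integrand vanishes in~$U_\delta$, so~\eqref{eq:localized} and~\eqref{eq:R-small} give
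\begin{equation}
\limsup_{k\to\infty}b_k\leq E.
\end{equation}

Now let~$w_k$ be the minimizer in~\eqref{eq:bk} for the first medium.
By~\eqref{eq:R-lower},
\begin{equation}
\label{eq:wk}
\limsup_{k\to\infty}\int_Y\bigl(\abs{\nabla w_k}^p+\abs{\nabla u_k}^{p-2}\abs{\nabla w_k}^2\bigr)\leq CE,
\end{equation}
with~$C$ independent of~$\delta$.
A subsequence converges weakly to some $w^\delta\in\W(Y)$ with trace~$f$ on~$\partial B$, and $\int_Y\lvert\nabla w^\delta\rvert^p\leq CE$.

Because $p>2$, it follows from~\eqref{eq:localized} and~\eqref{eq:wk} that $\nabla w_k\to0$ in measure on $O\cap Y$.
Hence $\nabla w^\delta=0$ there, and~$w^\delta$ is constant along each needle.
The constant is the value of~$f$ at the initial point, so $w^\delta=0$ on~$\gamma_0$ and $w^\delta=1$ on~$\gamma_1$.
Since $R\geq0$, we also obtain from~\eqref{eq:localized}, \eqref{eq:R-small} and weak lower semicontinuity that
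\begin{equation}
\int_{Y\setminus U_\delta}\sigma\lvert\nabla w^\delta\rvert^p
\leq\liminf_{k\to\infty}\int_{Y\setminus U_\delta}\sigma R(\nabla u_k,\nabla w_k)\leq E.
\end{equation}

Finally let $\delta\to0$ along a sequence for which~$w^\delta$ converges weakly, and hence uniformly, to some~$w$.
This function is a competitor for~$\capa(\gamma_0,\gamma_1)$.
Its energy outside any fixed neighbourhood of~$\gamma$ is at most~$E$.
As~$\gamma$ has measure zero, $\capa(\gamma_0,\gamma_1)\leq E$.
\end{proof}

\subsection{Recovering the conductivity and the types}

Let~$c_p$ be the infimum of $\int_{\R^2}\abs{\nabla\phi}^p$ over all $\phi\in W^{1,p}_{\mathrm{loc}}(\R^2)$ that equal zero on~$[1,\infty)$ and one on~$(-\infty,-1]$.
It is positive by Morrey's inequality.
It is finite because the function $\alpha(z)=\abs{\arg z}/\pi$, with $\arg z\in(-\pi,\pi]$, takes the required values and has $\abs{\nabla\alpha}=1/(\pi\abs{z})$, which is in~$L^p$ outside the unit disc.

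Given $z\in Y$, choose a simple polygonal arc that has both endpoints on~$\partial B$, otherwise lies in~$Y$, and contains a horizontal segment centred at~$z$.
For small $t>0$, removing the open segment from $z-t$ to $z+t$ leaves two disjoint needles.
We call the one ending at $z+t$ the needle~$\gamma_0^t$ and the other~$\gamma_1^t$.

\begin{lemma}
\label{lma:gap}
If $z\in Y$ is a Lebesgue point of~$\sigma$, then
\begin{equation}
\lim_{t\to0}t^{p-2}\capa(\gamma_0^t,\gamma_1^t)=c_p\sigma(z).
\end{equation}
\end{lemma}

\begin{proof}
The functions $\sigma_t=\sigma(z+t\,\cdot\,)$ are uniformly bounded and converge to~$\sigma(z)$ in measure on every disc.
The substitution $x\mapsto z+tx$ turns~$t^{p-2}$ times the energy for~$\sigma$ into the energy for~$\sigma_t$.

For the upper bound let~$\phi$ be a competitor for~$c_p$ with finite energy and $0\leq\phi\leq1$.
Interpolating with a cut-off function in $B_{2M}\setminus B_M$ gives a competitor~$\phi_M$ that equals~$\phi$ in~$B_M$ and~$\alpha$ outside~$B_{2M}$, with
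\begin{equation}
e_M\coloneqq\int_{\R^2\setminus B_M}\abs{\nabla\phi_M}^p\leq CM^{2-p}+C\int_{\R^2\setminus B_M}\abs{\nabla\phi}^p.
\end{equation}
Fix a small closed disc in~$Y$ about~$z$ that meets the arc only in a diameter, and use the function $\phi_M((\,\cdot-z)/t)$ in it.
For small~$t$ its values on the boundary of the disc are $\alpha(\,\cdot-z)$.
It can therefore be continued outside the disc by a fixed Lipschitz function that takes the required values on the needles and vanishes near~$\partial X$.
By dominated convergence and $p>2$,
\begin{equation}
\limsup_{t\to0}t^{p-2}\capa(\gamma_0^t,\gamma_1^t)\leq\sigma(z)\int_{B_M}\abs{\nabla\phi}^p+Ce_M.
\end{equation}
Let $M\to\infty$ and take the infimum over~$\phi$.

For the lower bound let~$w_t$ be a minimizer for the capacity and let $\phi_t=w_t(z+t\,\cdot\,)$.
By the upper bound the gradients of~$\phi_t$ are bounded in~$L^p$, and $\phi_t(1)=0$.
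Any sequence $t\to0$ thus has a subsequence along which~$\phi_t$ converges locally uniformly, and weakly in~$W^{1,p}_{\mathrm{loc}}(\R^2)$, to a competitor~$\phi$ for~$c_p$.
Then $\sigma_t^{1/p}\nabla\phi_t\to\sigma(z)^{1/p}\nabla\phi$ weakly in~$L^p$ on every disc.
Weak lower semicontinuity completes the proof.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:interior}]
By lemma~\ref{lma:duality} we may assume $p>2$.
Proposition~\ref{prop:domain} gives $X=\tilde X$.
Proposition~\ref{prop:capacity} and lemma~\ref{lma:gap} give $\sigma=\tilde\sigma$ at all common Lebesgue points in~$Y$, and both functions equal one in~$B$.

Let~$S$ be a component of~$\partial X$.
Since~$X$ is Lipschitz, there are two disjoint simple polygonal arcs from~$\partial B$ to~$S$ that lie in~$Y$ apart from their endpoints.
Shortening each of them by length~$t$ at the end on~$S$ gives two needles.

If~$S$ is insulating, take a Lipschitz function that equals zero on the first arc, one on the second arc, and zero on $\partial X\setminus S$.
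It is a competitor for every~$t$, so the capacity stays bounded as $t\to0$.
If~$S$ is superconductive, every competitor is constant on~$S$.
It then changes by at least~$1/2$ between the tip of one needle and a point of~$S$ within distance~$t$.
By Morrey's inequality the capacity is at least~$ct^{2-p}$, which tends to infinity.

The capacities thus determine the type of~$S$, and by proposition~\ref{prop:capacity} it is the same for both media.
\end{proof}

\end{document}
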